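\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theor}{Theorem}
\newtheorem{prop}[theor]{Proposition}
\newtheorem{cor}[theor]{Corollary}
\newtheorem{lemma}[theor]{Lemma}

\def\R{{\mathbb R}}
\def\Prob{{\mathbb P}}
\def\Exp{{\mathbb E}}
\def\Sph{{\rm S}}
\def\Id{{\rm Id}}
\def\tr{{\rm tr}}
\def\HS{{\rm HS}}
\def\Graph{{\mathcal G}}
\def\Hil{{\mathcal H}}
\def\ind{{\bf 1}}
\def\eps{\varepsilon}

\begin{document}

\title{Optimal bounds for sample covariance matrices\\ of heavy-tailed distributions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $2<p\leq 4$, and let $X$ be an isotropic random vector in $\R^n$ with
$\sup_{a\in\Sph^{n-1}}\Exp|\langle X,a\rangle|^p\leq B$. We show that the sample covariance matrix
of $N$ independent copies of $X$ satisfies
$$K^{-1}\,\Exp\|\Sigma_N-\Id_n\|\leq\frac MN+\sqrt{\frac nN}\,\Bigl(\frac Mn\Bigr)^{1-p/4},
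\qquad M:=\Exp\max_{i\leq N}\|X_i\|^2,$$
where $K=K(p,B)$. The bound is optimal for all $n\geq2$, $N$ and $M$, and has a dimension-free form.
Our estimates remove the logarithm from a theorem of Tikhomirov, give the Bai--Yin rate at the
endpoint $p=4$, and answer Tikhomirov's question on bounded vectors affirmatively.
When $n/N$ converges and $M$ is asymptotically as small as possible, we also find the optimal
limiting bounds for both extreme eigenvalues, for every $p>2$.
\end{abstract}

\section{Introduction}

Let $X$ be a random vector in $\R^n$, let $X_1,\dots,X_N$ be its independent copies, and put
$$\Sigma:=\Exp XX^T,\qquad \Sigma_N:=\frac1N\sum_{i=1}^NX_iX_i^T.$$
For centered $X$ these are the covariance matrix and its usual estimator; centering will play no role below.
We study the spectral norm $\|\Sigma_N-\Sigma\|$ when $X$ has only a few moments.
The vector is called {\it isotropic} if $\Sigma=\Id_n$.

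The benchmark is the Bai--Yin theorem \cite{YBK,BY}. If $X$ has i.i.d.\ standardized coordinates with a finite
fourth moment and $n/N\to y\in(0,1)$, then the extreme eigenvalues of $\Sigma_N$ tend to $(1\pm\sqrt y)^2$,
so the error has order $\sqrt{n/N}$. For an arbitrary isotropic vector with $\|X\|\leq C\sqrt n$,
Rudelson's inequality \cite{R} gives $\sqrt{n\log n/N}$ for $N\geq n\log n$, and the logarithm is needed.
It was removed for log-concave vectors in \cite{ALPT}, and under tail conditions on projections of all ranks in \cite{SV}.
The weaker assumption
\begin{equation}\label{eq: B}
\sup_{a\in\Sph^{n-1}}\Exp|\langle X,a\rangle|^p\leq B
\end{equation}
was treated in \cite{MP} for $p>8$ and in \cite{GLPT} for $p>4$. Tikhomirov \cite{T} then proved that for
isotropic $X$, every $p>2$ and $N\geq 2n$,
\begin{equation}\label{eq: T}
K^{-1}\|\Sigma_N-\Id_n\|\leq\frac1N\max_{i\leq N}\|X_i\|^2+\Bigl(\frac nN\Bigr)^{1-2/p}\log^4\frac Nn
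+\Bigl(\frac nN\Bigr)^{1-2/\min(p,4)}
\end{equation}
with probability at least $1-\frac1n$, where $K=K(p,B)$. For $p>4$, dimension-free versions were obtained by
Abdalla and Zhivotovskiy \cite{AZ} and by Jirak, Minsker, Shen and Wahl \cite{JMSW}.

Three questions were left in the range $2<p\leq4$. The first is whether the logarithm in \eqref{eq: T} is needed.
The second is whether the rate $\sqrt{n/N}$ holds at $p=4$; this goes back to Vershynin \cite{V} and is recorded
as open in the remark following \cite[Theorem~2]{AZ}. The third is the Problem that closes \cite{T}: does the rate
$\sqrt{n/N}$ hold for $2<p<4$ if $\|X\|\leq C\sqrt n$ almost surely? Our main result settles all three.

\begin{theor}\label{t: main}
There is a universal constant $C$ with the following property. Let $2<p\leq4$ and $\kappa:=2/(p-2)$.
Let $X$ be a random vector in $\R^n$, and let $L>0$, $r\geq1$ be such that
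\begin{equation}\label{eq: Lr}
\sup_{a\in\Sph^{n-1}}\Exp|\langle X,a\rangle|^p\leq L^{p/2},\qquad \Exp\|X\|^p\leq(rL)^{p/2}.
\end{equation}
Then for every $N\geq1$, with probability at least $1-\frac1r$,
\begin{equation}\label{eq: main prob}
\|\Sigma_N-\Sigma\|\leq C\kappa\Bigl(\frac1N\max_{i\leq N}\|X_i\|^2+L\Bigl(\frac rN\Bigr)^{1-2/p}\Bigr).
\end{equation}
Moreover, with $M:=\Exp\max_{i\leq N}\|X_i\|^2$,
\begin{equation}\label{eq: main exp}
\Exp\|\Sigma_N-\Sigma\|\leq C\kappa\,\frac MN+CL\sqrt{\frac{\kappa r}N}\,\Bigl(\frac M{rL}\Bigr)^{1-p/4}.
\end{equation}
\end{theor}

For $p>4$ one applies the theorem with the exponent $4$. Under \eqref{eq: B}, Minkowski's inequality allows
$L=B^{2/p}$ and $r=n$. Thus \eqref{eq: T} holds without the logarithmic term, and so does its
non-isotropic form in \cite{T}, by passing to $\Sigma^{-1/2}X$.
If $\Exp|\langle X,a\rangle|^p\leq B\langle\Sigma a,a\rangle^{p/2}$ for all $a$, we may instead take
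$L=B^{2/p}\|\Sigma\|$ and the effective rank $r=\tr\,\Sigma/\|\Sigma\|$. For $p=4$ this gives
$$\Exp\|\Sigma_N-\Sigma\|\leq\frac CN\,\Exp\max_{i\leq N}\|X_i\|^2+C\sqrt B\,\|\Sigma\|\sqrt{\frac rN},$$
which extends \cite[Theorem~2]{AZ} to the endpoint.

The third question is answered by the next statement. It is Rudelson's inequality with the logarithm replaced by $\kappa$.

\begin{cor}\label{c: bounded}
Let $2<p\leq 4$, let the first inequality in \eqref{eq: Lr} hold, and let $\|X\|^2\leq M$ a.s., where $M\geq L$. Then
$$\|\Sigma_N-\Sigma\|\leq C\Bigl(\frac{\kappa M}N+\sqrt{\frac{\kappa LM}N}\Bigr)$$
in expectation, and also with probability at least $1-L/M$.
\end{cor}

\bigskip

In Section~\ref{s: opt} we show that \eqref{eq: main exp} is attained, up to a factor depending on $p$, for all
admissible $n\geq2$, $N$ and $M$, and that neither power of $\kappa$ can be lowered.
One may ask for more, namely for the order of the error for each individual distribution.

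\begin{theor}\label{t: two}
Let $2<p\leq4$, $\eps\in(0,1]$, $n\geq2$ and $N^{4/p-1}\leq n^{1-\eps}$. Let $X$ be isotropic and satisfy \eqref{eq: B}. Put
$M:=\Exp\max_{i\leq N}\|X_i\|^2$ and $V:=\Exp\|X\|^2XX^T\ind_{\{\|X\|^2\leq2M\}}$. Then
$$c\Bigl(\frac MN+\sqrt{\frac{\|V\|}N}\Bigr)\leq\Exp\|\Sigma_N-\Id_n\|\leq K\Bigl(\frac MN+\sqrt{\frac{\|V\|}N}\Bigr),$$
where $c>0$ is universal and $K=K(p,B,\eps)$. For $p=4$ the restriction on $N$ is void, and $\|V\|$ may be replaced by $n$.
\end{theor}

The lower bound is of a known type (cf.\ \cite{Tropp}); the content is the upper bound.
For $p<4$ the range of $N$ is essentially optimal, since the upper bound fails once $N^{4/p-1}\geq n$.

\bigskip

The method also produces exact constants.

\begin{theor}\label{t: edges}
Let $p>2$, $B\geq1$ and $b:=\lfloor p/(p-2)\rfloor$. For each $n$, let $X=X^{(n)}$ be an isotropic vector in $\R^n$
satisfying \eqref{eq: B}. Assume that $n/N\to y\in(0,\infty)$ and that $\frac1n\max_{i\leq N}\|X_i\|^2\to1$ in probability. Then:
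\begin{enumerate}
\item[1)] $\lambda_{\min}(\Sigma_N)\to(1-\sqrt y)_+^2$ in probability;
\item[2)] if $(b-1)\sqrt y\leq1$, then $\lambda_{\max}(\Sigma_N)\to(1+\sqrt y)^2$ in probability;
\item[3)] if $(b-1)\sqrt y>1$, then $\Prob\{\lambda_{\max}(\Sigma_N)>by+\frac b{b-1}+\eps\}\to0$ for every $\eps>0$.
Once $B$ exceeds a universal constant, $by+\frac{b}{b-1}$ cannot be replaced by a smaller number.
\end{enumerate}
\end{theor}

So both Bai--Yin limits hold for all $y$ if $p>4$, for $y\leq1$ if $p>3$, and for $y\leq(p-2)^2/4$ in general.
Chafa\"\i\ and Tikhomirov \cite{CT} obtained such limits under tail conditions on projections of every rank; here only the ranks $1$ and $n$ enter.
The value in 3) is an outlier location of the Baik--Ben Arous--P\'ech\'e type \cite{BBP}.
A staircase of such outliers was found by Li, Lin, Liu, Xie and Zhao \cite{LLLXZ} for sample correlation
matrices of data with i.i.d.\ heavy-tailed entries.

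\bigskip

Our proof uses neither nets nor chaining. After Poissonization, multiplication by the error matrix acts on vector-valued
orthogonal polynomials as the sum of a raising, a lowering and a diagonal operator. This representation is classical.
Fock space representations were recently used to bound norms of random matrices by Heidary \cite{H} and by
Bandeira, Kunisky, Nizi\'c-Nikolac, Pesenti and Wang \cite{BKNPW}. The general inequalities of \cite{BKNPW},
like those of \cite{BvH}, leave a power of $\log n$ in front of $\frac1N\max_i\|X_i\|^2$ in our setting.
To remove it we borrow from \cite{T} the idea of coloring vectors so that each color class is almost orthogonal.
The new step is to color the multi-indices of the polynomials instead of the sample.
On polynomials with few colors the operator obeys a bound with no logarithm, while each further color costs a negative power of $r$.
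Proposition~\ref{p: leak} turns these two facts into a tail estimate.

Section~\ref{s: prelim} contains auxiliary lemmas, and Section~\ref{s: coloring} introduces the coloring.
The operator is estimated in Section~\ref{s: det}, and tail bounds are derived in Section~\ref{s: prob}.
The theorems are proved in Sections~\ref{s: proof} and~\ref{s: edges}, and the examples are given in Section~\ref{s: opt}.

\section{Preliminaries}\label{s: prelim}

We write $\|\cdot\|$ for the Euclidean and the operator norm, and $\|\cdot\|_{\HS}$ for the Hilbert--Schmidt norm.
The letters $C,c$ denote positive universal constants, and
$$Z:=N(\Sigma_N-\Sigma).$$
By H\"older's inequality, the first condition in \eqref{eq: Lr} implies, for any $p>2$ and any random variable $\zeta\geq0$,
\begin{equation}\label{eq: holder}
\|\Exp\,\zeta XX^T\|\leq L\bigl(\Exp\,\zeta^{p/(p-2)}\bigr)^{1-2/p}.
\end{equation}
If $X$ is bounded, we can round its coordinates towards zero on a fine grid. The resulting vector takes finitely
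many values, is not longer than $X$, and is uniformly as close to $X$ as we wish. We refer to this as {\it rounding}.

\begin{lemma}\label{l: trunc}
Let $M:=\Exp\max_{i\leq N}\|X_i\|^2<\infty$. Then $N\,\Exp\|X\|^2\ind_{\{\|X\|^2>2M\}}\leq2M$.
In particular, the matrix $Z'$ corresponding to $X':=X\ind_{\{\|X\|^2\leq2M\}}$ satisfies $\Exp\|Z-Z'\|\leq4M$.
\end{lemma}
\begin{proof}
The events $\{\|X_i\|^2>2M\geq\max_{j\neq i}\|X_j\|^2\}$, $i\leq N$, are disjoint, and
$\Prob\{\max_{j\neq i}\|X_j\|^2\leq2M\}\geq\frac12$. By independence,
$M\geq\frac N2\,\Exp\|X\|^2\ind_{\{\|X\|^2>2M\}}$.
\end{proof}

\begin{lemma}\label{l: poisson}
Let $\nu$ be a Poisson variable with mean $N$, independent of an infinite sample $X_1,X_2,\dots$ of a bounded vector $X$, and let
$$Y:=\sum_{i\leq\nu}X_iX_i^T-N\Sigma.$$
Then $\Exp(Y\,|\,\Sigma_N)=\vartheta_NZ$, where $1-\frac1{2\sqrt N}\leq\vartheta_N\leq1$.
\end{lemma}
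\begin{proof}
The conditional expectation of $X_iX_i^T$ is $\Sigma_N$ for $i\leq N$ and $\Sigma$ for $i>N$. Since $\Exp\nu=N$, the identity holds with
$\vartheta_N=\frac1N\Exp\min(\nu,N)=1-\frac1{2N}\Exp|\nu-N|$.
\end{proof}

\begin{lemma}\label{l: lower}
Let $X$ be isotropic, $n\geq2$, and let $M,V$ be as in Theorem~\ref{t: two}. Then
$$C\,\Exp\|Z\|\geq\frac1{\sqrt n}\,\Exp\Bigl(\sum_{i=1}^N\|X_i\|^4\Bigr)^{1/2}\geq\sqrt{nN},
\qquad C\,\Exp\|Z\|\geq M+\sqrt{N\|V\|}.$$
\end{lemma}
\begin{proof}
Put $Z_i:=X_iX_i^T-\Id_n$. By symmetrization and the Khintchine--Kahane inequality \cite{LT}, we have
$\Exp\|Z\|\geq\frac12\Exp\max_i\|Z_i\|$, and $\Exp|Z|\geq c\,\Exp(\sum_i|Z_i|^2)^{1/2}$ for any Euclidean seminorm $|\cdot|$.
As $n\geq2$,
$$\|Z_i\|_{\HS}\geq\|Z_i\|=\max\bigl(|\|X_i\|^2-1|,1\bigr)\geq\|X_i\|^2/2.$$
Hence $\Exp\|Z\|\geq M/4$. The first chain follows from $\|Z\|\geq n^{-1/2}\|Z\|_{\HS}$ and the Cauchy--Schwarz inequality.

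Finally, suppose that $\sigma:=\sqrt{N\|V\|}\geq M$. Let $a$ be a top unit eigenvector of $V$, and let
$W:=\sum_i\|X_i\|^2\langle X_i,a\rangle^2\ind_{\{\|X_i\|^2\leq2M\}}$.
Then $\Exp W=\sigma^2$ and $\Exp W^2\leq\sigma^4+4M^2\sigma^2\leq5\sigma^4$, so
$\Exp\sqrt W\geq(\Exp W)^{3/2}(\Exp W^2)^{-1/2}\geq\sigma/\sqrt5$.
Since $\|Z_ia\|\geq\|X_i\|\,|\langle X_i,a\rangle|-1$, we get
$\Exp\|Za\|\geq c(\sigma/\sqrt5-\sqrt N)$. The term $\sqrt N$ is absorbed by the first chain.
\end{proof}

We will use the Charlier polynomials $c_0=1,c_1,c_2,\dots$, which are orthonormal for the Poisson law with mean $\mu$.
They satisfy (see \cite{Chihara})
\begin{equation}\label{eq: charlier}
(k-\mu)\,c_j(k)=\sqrt{\mu(j+1)}\,c_{j+1}(k)+j\,c_j(k)+\sqrt{\mu j}\,c_{j-1}(k).
\end{equation}

\section{Coloring the polynomials}\label{s: coloring}

From here up to and including Proposition~\ref{p: leak}, the vector $X$ takes finitely many values and $\|X\|^2\leq M$.
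Denote its non-zero values by $x_s$, $s\in S$, and put $\mu_s:=N\,\Prob\{X=x_s\}$. The matrix from Lemma~\ref{l: poisson} is
$$Y=\sum_{s\in S}(\nu_s-\mu_s)\,x_sx_s^T,$$
where the $\nu_s$ are independent Poisson variables with means $\mu_s$.

For a multi-index $\alpha\in\{0,1,\dots\}^S$, let $|\alpha|:=\sum_s\alpha_s$, and let $c_\alpha$ be the product over $s$ of the
Charlier polynomials of degrees $\alpha_s$ in $\nu_s$. Let $\Hil$ be the space of $\R^n$-valued polynomials in the $\nu_s$, with the
inner product $\langle f,g\rangle_\Hil:=\Exp\langle f,g\rangle$.
Every $f\in\Hil$ is a finite sum $\sum_\alpha c_\alpha f_\alpha$ with $f_\alpha\in\R^n$, and $\|f\|_\Hil^2=\sum_\alpha\|f_\alpha\|^2$.
By \eqref{eq: charlier}, multiplication by $Y$ acts on $\Hil$ as $R+R^*+D$, where
\begin{equation}\label{eq: RD}
(Rf)_\beta=\sum_{s:\,\beta_s\geq1}\sqrt{\mu_s\beta_s}\,\langle x_s,f_{\beta-e_s}\rangle x_s,\qquad
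(Df)_\beta=\sum_s\beta_s\langle x_s,f_\beta\rangle x_s.
\end{equation}

Fix an integer $m\geq2$ and weights $w_s$ with $\|x_s\|^2\leq w_s\leq M$. We will need only the choices $w_s=\|x_s\|^2$ and $w_s\equiv M$.
Put $u_s:=x_s/\sqrt{w_s}$, so that $\|u_s\|\leq1$. For $s,t\in S$, not necessarily distinct, write
$$s\sim t\quad\mbox{if}\quad|\langle u_s,u_t\rangle|>m^{-2}.$$
Write $s\sim\alpha$ if $s\sim t$ for some $t$ with $\alpha_t\geq1$.
Let $\Graph_\alpha$ be the graph with $\alpha_s$ vertices of type $s$ for each $s$, in which two distinct vertices are adjacent
when their types are related by $\sim$. Let $\chi(\alpha)$ be its chromatic number, with $\chi(0)=0$. Then
\begin{equation}\label{eq: step}
\chi(\alpha)\leq\chi(\alpha+e_s)\leq\chi(\alpha)+1,\qquad
\chi(\alpha+e_s)=\chi(\alpha)\ \mbox{ if $\alpha\neq0$ and $s\not\sim\alpha$}.
\end{equation}
If $|\alpha|\leq m$, the Gram matrix of the vectors $u_s$ in one color class has diagonal entries at most $1$ and
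off-diagonal entries at most $m^{-2}$ in absolute value. Summing over the classes, we get
\begin{equation}\label{eq: gram}
\Bigl\|\sum_s\alpha_su_su_s^T\Bigr\|\leq\Bigl(1+\frac1m\Bigr)\chi(\alpha),\qquad|\alpha|\leq m.
\end{equation}

Let $\Pi_j$ be the orthogonal projection in $\Hil$ that keeps the coefficients $f_\alpha$ with $|\alpha|\leq m$ and $\chi(\alpha)=j$.
Let $\Hil_b$ be the range of $\Pi_0+\dots+\Pi_b$. Two variances will govern the estimates:
$$\sigma^2:=\Bigl\|\sum_s\mu_sw_sx_sx_s^T\Bigr\|,\qquad
\tau^2:=\max_{|\alpha|\leq m}\Bigl\|\sum_{s\sim\alpha}\mu_sw_sx_sx_s^T\Bigr\|.$$
Clearly $\tau\leq\sigma$. The moment assumption makes $\tau$ much smaller.

\begin{lemma}\label{l: tau}
Let $p>2$ and $\sup_{a\in\Sph^{n-1}}\Exp|\langle X,a\rangle|^p\leq L^{p/2}$. If $p\leq4$ or $w_s\equiv M$, then
$$\tau^2\leq NL^{p/2}M^{2-p/2}m^{5(p/2-1)}.$$
\end{lemma}
\begin{proof}
Fix $\alpha$ with $|\alpha|\leq m$. Let $w:=w_s$ if $X=x_s$ with $s\sim\alpha$, and $w:=0$ otherwise.
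If $w\neq0$, then $\sqrt w\leq m^2|\langle X,u_t\rangle|$ for one of the at most $m$ indices $t$ with $\alpha_t\geq1$. Hence
$\Exp w^{p/2}\leq m^{2p+1}L^{p/2}$. In both cases $w\leq M^{2-p/2}w^{p/2-1}$, so \eqref{eq: holder} gives
$$\|\Exp\,wXX^T\|\leq M^{2-p/2}L\bigl(m^{2p+1}L^{p/2}\bigr)^{1-2/p}.$$
It remains to note that $(2p+1)(1-2/p)\leq5(p/2-1)$.
\end{proof}

\section{Quadratic forms --- Deterministic estimates}\label{s: det}

\begin{lemma}\label{l: crude}
For every integer $b\geq1$ and every $f\in\Hil_b$,
$$|\langle f,Yf\rangle_\Hil|\leq\bigl(2\sqrt{2b}\,\sigma+2bM\bigr)\|f\|_\Hil^2.$$
Further, $\|\Pi_{j+1}Y\Pi_j\|\leq2\sqrt j\,\tau$ for $j\geq1$, and $\Pi_kY\Pi_j=0$ whenever $k\geq j+2$.
\end{lemma}
\begin{proof}
By \eqref{eq: RD}, $(Rf)_\beta$ is the combination of the vectors $\sqrt{\beta_s}\,u_s$ with coefficients
$\sqrt{\mu_sw_s}\,\langle x_s,f_{\beta-e_s}\rangle$. Therefore \eqref{eq: gram} gives, for $|\beta|\leq m$,
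\begin{equation}\label{eq: R}
\|(Rf)_\beta\|^2\leq2\chi(\beta)\sum_{s:\,\beta_s\geq1}\mu_sw_s\langle x_s,f_{\beta-e_s}\rangle^2.
\end{equation}
Sum over $\beta$ with $|\beta|\leq m$ and $\chi(\beta)\leq b$. Each pair $(\alpha,s)=(\beta-e_s,s)$ occurs at most once, so the
sum is at most $2b\sigma^2\|f\|_\Hil^2$. Thus $|\langle f,Rf\rangle_\Hil|\leq\sqrt{2b}\,\sigma\|f\|_\Hil^2$ for $f\in\Hil_b$.
Since $w_s\leq M$, \eqref{eq: gram} also gives $0\leq\langle f,Df\rangle_\Hil\leq2bM\|f\|_\Hil^2$. This proves the first assertion.

By \eqref{eq: step}, the operators $R^*$ and $D$ do not increase $\chi$, and $R$ increases it by at most one.
If $f=\Pi_jf$ with $j\geq1$ and $\chi(\beta)=j+1$, then only the indices $s\sim\beta-e_s$ contribute to \eqref{eq: R}.
Summing over such $\beta$, we get $\|\Pi_{j+1}Rf\|_\Hil^2\leq2(j+1)\tau^2\|f\|_\Hil^2\leq4j\tau^2\|f\|_\Hil^2$.
\end{proof}

The following refinement is needed only for Theorem~\ref{t: edges}. Its proof completes squares, as in Lehner-type bounds \cite{Lehner,BKNPW},
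with a weight that depends on whether a vertex is isolated.

\begin{lemma}\label{l: sharp}
Let $w_s\equiv M$, let $\tau^2\leq\delta NM$ for some $\delta>0$, and let $f\in\Hil_b$ be a unit vector.
If $\theta>0$ and $(b-1)\theta\leq1$, then
$$\langle f,Yf\rangle_\Hil\leq N\bigl(\theta\|\Sigma\|+\sqrt\delta\bigr)+\Bigl(1+\frac1\theta\Bigr)\bigl(1+\sqrt\delta\bigr)\Bigl(1+\frac2m\Bigr)M.$$
If $0<\theta\leq1$, then
$$\langle f,Yf\rangle_\Hil\geq-N\bigl(\theta\|\Sigma\|+\delta\bigr)-\Bigl(\frac1\theta-1\Bigr)\Bigl(1+\frac1m\Bigr)M.$$
\end{lemma}
\begin{proof}
Put $g_{\alpha,s}:=\sqrt{\mu_s}\,\langle x_s,f_\alpha\rangle$ and $h_{\alpha,s}:=\sqrt{\alpha_s+1}\,\langle x_s,f_{\alpha+e_s}\rangle$. Then
$$\langle f,Yf\rangle_\Hil=\sum_{\alpha,s}\bigl(2g_{\alpha,s}h_{\alpha,s}+h_{\alpha,s}^2\bigr),\qquad
\sum_{\alpha,s}g_{\alpha,s}^2\leq N\|\Sigma\|,\qquad\sum_\alpha\sum_{s\sim\alpha}g_{\alpha,s}^2\leq N\delta.$$
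Let $\beta=\alpha+e_s$. Then $s\not\sim\alpha$ exactly when the vertices of type $s$ are isolated in $\Graph_\beta$.
Also, $h_{\alpha,s}^2$ is the sum of $M\langle u_i,f_\beta\rangle^2$ over these $\beta_s$ vertices $i$, where $u_i:=u_s$.

For the upper bound, use $2gh\leq\theta g^2+h^2/\theta$ if $s\not\sim\alpha$, and $2gh\leq g^2/\sqrt\delta+\sqrt\delta\,h^2$ if $s\sim\alpha$. We get
$$\langle f,Yf\rangle_\Hil\leq N\bigl(\theta\|\Sigma\|+\sqrt\delta\bigr)+M\sum_\beta\sum_{i\in\Graph_\beta}\omega_i\langle u_i,f_\beta\rangle^2,$$
where $\omega_i=1+1/\theta$ for isolated vertices and $\omega_i=1+\sqrt\delta$ for the others.
Put $\omega:=(1+1/\theta)(1+\sqrt\delta)$, and fix $\beta$ with $f_\beta\neq0$. Consider the Gram matrix of the vectors $\sqrt{\omega_i}\,u_i$.
Deleting the off-diagonal entries in the rows and columns of isolated vertices changes its norm by at most $\omega/m$.
What remains is a diagonal block of norm at most $\omega$, and the block of non-isolated vertices.
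By \eqref{eq: gram}, the latter has norm at most $(1+\sqrt\delta)(1+\frac1m)b\leq(1+\frac1m)\omega$, because $b\leq1+1/\theta$.
So the inner sum is at most $(1+\frac2m)\omega\|f_\beta\|^2$.

For the lower bound, use $2gh+h^2\geq-\theta g^2-(1/\theta-1)h^2$ if $s\not\sim\alpha$, and $2gh+h^2\geq-g^2$ if $s\sim\alpha$.
Only isolated vertices then contribute terms $h^2$. They form an independent set, so \eqref{eq: gram} applies to them with one color.
\end{proof}

\section{Quadratic forms --- Probabilistic estimates}\label{s: prob}

We now pass from bounds on $\Hil_b$ to the spectrum of the random matrix.

\begin{prop}\label{p: leak}
Let $b\geq1$, and suppose that $\lambda_-\leq\langle f,Yf\rangle_\Hil\leq\lambda_+$ for all unit vectors $f\in\Hil_b$, where $\lambda_-<\lambda_+$.
Put $d:=(\lambda_+-\lambda_-)/2$ and fix $t>0$. For a symmetric matrix $A$, let
$$\Phi(A):=\max\bigl(\lambda_{\max}(A)-\lambda_+-t,\ \lambda_--t-\lambda_{\min}(A),\ 0\bigr).$$
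Then
$$\Exp\,\Phi(\vartheta_NZ)^2\leq N\,\Exp\|X\|^4\,\biggl[\Bigl(\frac d{d+t}\Bigr)^{m-1}+\Bigl(\frac{2\sqrt b\,\tau}t\Bigr)^b\biggr]^2.$$
\end{prop}
\begin{proof}
Put $\lambda_0:=(\lambda_++\lambda_-)/2$, $\lambda:=d+t$, $\gamma:=2\sqrt b\,\tau$, and $Q_j:=\Pi_j+\dots+\Pi_b$ for $0\leq j\leq b$.
By assumption, $\|Q_0(Y-\lambda_0)Q_0\|\leq d$. Fix $a\in\R^n$ and define
$$\psi_0:=Ya,\qquad\psi_{k+1}:=Q_0(Y-\lambda_0)\psi_k.$$
Then $\psi_0=\Pi_1\psi_0$, the degree of $\psi_k$ is at most $k+1$, and $\|\psi_k\|_\Hil\leq d^k\|\psi_0\|_\Hil$.

First we show that the $\psi_k$ have little mass on multi-indices with many colors. For $2\leq j\leq b$, Lemma~\ref{l: crude} gives
$$Q_j\psi_{k+1}=Q_j(Y-\lambda_0)Q_j\psi_k+\Pi_jY\Pi_{j-1}\psi_k,$$
whence $\|Q_j\psi_{k+1}\|_\Hil\leq d\|Q_j\psi_k\|_\Hil+\gamma\|Q_{j-1}\psi_k\|_\Hil$.
Consider the convergent series $H_j:=\sum_{k\geq0}\lambda^{-k-1}\|Q_j\psi_k\|_\Hil$.
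We have $H_1\leq\|\psi_0\|_\Hil/t$. For $j\geq2$ we have $Q_j\psi_0=0$, so $\lambda H_j\leq dH_j+\gamma H_{j-1}$. Therefore
\begin{equation}\label{eq: H}
\gamma H_b\leq(\gamma/t)^b\|\psi_0\|_\Hil.
\end{equation}

Next, let $E$ be the spectral projection of the random $n\times n$ matrix $Y$ corresponding to $\{x:|x-\lambda_0|>\lambda\}$.
We keep the notation $\|\cdot\|_\Hil$ for the $L_2$ norm of an arbitrary random vector.
Pointwise, $\lambda\|E\psi_k\|\leq\|E(Y-\lambda_0)\psi_k\|$. For $k\leq m-2$ the polynomial $(Y-\lambda_0)\psi_k$ has degree at most $m$, so
it equals $\psi_{k+1}+\Pi_{b+1}Y\Pi_b\psi_k$. Thus
$$\lambda\|E\psi_k\|_\Hil\leq\|E\psi_{k+1}\|_\Hil+\gamma\|Q_b\psi_k\|_\Hil,\qquad0\leq k\leq m-2.$$
Iterating and using \eqref{eq: H}, we obtain
$$\|EYa\|_\Hil\leq\lambda^{-(m-1)}\|\psi_{m-1}\|_\Hil+\gamma H_b\leq\bigl[(d/\lambda)^{m-1}+(\gamma/t)^b\bigr]\|Ya\|_\Hil.$$
Square this and sum over an orthonormal basis of $\R^n$. Since $\Exp\|Y\|_{\HS}^2=N\,\Exp\|X\|^4$, the quantity
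$\Exp\|EY\|_{\HS}^2$ is bounded by the right-hand side of the desired inequality.

Constant vectors $f$ belong to $\Hil_b$ and satisfy $\langle f,Yf\rangle_\Hil=0$. Hence $\lambda_-\leq0\leq\lambda_+$, which implies $\Phi(Y)\leq\|EY\|_{\HS}$.
The function $\Phi^2$ is convex, so Lemma~\ref{l: poisson} and Jensen's inequality finish the proof.
\end{proof}

The next statement applies to arbitrary bounded vectors.

\begin{prop}\label{p: bounded}
Let $2<p\leq4$, $\kappa:=2/(p-2)$ and $\eps\in(0,1]$. Let $\|X\|^2\leq M$ a.s.\ and
$\sup_{a\in\Sph^{n-1}}\Exp|\langle X,a\rangle|^p\leq L^{p/2}$. Suppose that $v>0$ and $r\geq1$ satisfy
\begin{equation}\label{eq: abc}
N\bigl\|\Exp\|X\|^2XX^T\bigr\|\leq v^2,\qquad N\,\Exp\|X\|^4\leq rv^2,\qquad NL^{p/2}M^{2-p/2}\leq r^{-\eps/\kappa}v^2.
\end{equation}
Then, for a constant $C_\eps$ depending only on $\eps$,
$$\Exp\bigl(\|Z\|-C_\eps(\sqrt\kappa\,v+\kappa M)\bigr)_+^2\leq\frac{4v^2}r.$$
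\end{prop}
\begin{proof}
A fine rounding of $X$ satisfies the hypotheses with $L$ and $v$ increased by arbitrarily small amounts.
So we may assume that $X$ takes finitely many values. Take $w_s:=\|x_s\|^2$ and $m:=1+\lceil\log(2r)\rceil$.
Choose $r_0=r_0(\eps)\geq1$ so that $m^5\leq r^{\eps/2}$ whenever $r\geq r_0$, and put
$$b:=\bigl\lceil\max\bigl(4\kappa/\eps,\log(2r_0)\bigr)\bigr\rceil.$$
As $\kappa\geq1$, the ratio $b/\kappa$ is bounded by a function of $\eps$.

We have $\tau\leq\sigma\leq v$. By Lemma~\ref{l: crude}, Proposition~\ref{p: leak} applies with
$\lambda_\pm=\pm d$, $d:=2\sqrt{2b}\,v+2bM$, and $t:=2d$. Since $2\sqrt2>e$, it gives
$$\Exp(\vartheta_N\|Z\|-3d)_+^2\leq rv^2\Bigl[3^{-(m-1)}+\Bigl(\frac\tau{ev}\Bigr)^b\Bigr]^2.$$
The first term in the bracket is at most $\frac1{2r}$. If $r<r_0$, the second is at most $e^{-b}\leq\frac1{2r}$.
If $r\geq r_0$, Lemma~\ref{l: tau} and \eqref{eq: abc} give
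$$\tau^2/v^2\leq(m^5r^{-\eps})^{1/\kappa}\leq r^{-\eps/(2\kappa)},$$
and the second term is again at most $\frac1{2r}$. Finally, $\vartheta_N\geq\frac12$, so $\Exp(\|Z\|-6d)_+^2\leq4v^2/r$.
\end{proof}

\section{Proof of Theorems~\ref{t: main} and~\ref{t: two}}\label{s: proof}

\begin{proof}[Proof of Theorem~\ref{t: main} and Corollary~\ref{c: bounded}]
For $T>0$, let $X^{[T]}:=X\ind_{\{\|X\|^2\leq T\}}$, and let $Z^{[T]}$ be the corresponding matrix $Z$. Put
$$M_0:=Lr^{1-2/p}N^{2/p},\qquad v(T)^2:=NL^{p/2}r^{p/2-1}T^{2-p/2}=M_0^{p/2}T^{2-p/2}.$$
We have $\|X^{[T]}\|^2\leq T^{2-p/2}\|X\|^{p-2}$. By \eqref{eq: Lr} and \eqref{eq: holder}, the vector $X^{[T]}$ therefore satisfies \eqref{eq: abc}
with $T$ in place of $M$, $v=v(T)$ and $\eps=1$. Hence
\begin{equation}\label{eq: level}
\Exp\bigl(\|Z^{[T]}\|-C(\sqrt\kappa\,v(T)+\kappa T)\bigr)_+^2\leq4v(T)^2/r.
\end{equation}
Taking $T=2\,\Exp\max_i\|X_i\|^2$ and using Lemma~\ref{l: trunc}, we get \eqref{eq: main exp}.
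In the setting of the corollary take $r=M/L$ and $T=M$. Then $v(T)^2=NLM$, and both assertions follow from \eqref{eq: level}, the second by Markov's inequality.

To prove \eqref{eq: main prob}, let $M_j:=2^jM_0$ for $j\geq0$. Then $v(M_j)^2\leq2^{-j}M_j^2$, so \eqref{eq: level} gives
$$\Prob\bigl\{\|Z^{[M_j]}\|>(2C\kappa+3)M_j\bigr\}\leq\frac4{9r}\,2^{-j}.$$
With probability at least $1-\frac1r$ none of these events occurs.
Next, $\Prob\{\|X\|^2>M_0\}\leq(rL/M_0)^{p/2}=r/N$. So by \eqref{eq: holder}, for every $j$,
$$N\bigl\|\Exp XX^T\ind_{\{\|X\|^2>M_j\}}\bigr\|\leq NL(r/N)^{1-2/p}=M_0.$$
Let $j$ be the least index with $M_j\geq\max_i\|X_i\|^2$. Truncation at $M_j$ does not change the sample, whence
$\|Z\|\leq\|Z^{[M_j]}\|+M_0$. Since $M_j\leq\max(M_0,2\max_i\|X_i\|^2)$, we obtain \eqref{eq: main prob}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t: two}]
The lower bound is contained in Lemma~\ref{l: lower}. For the upper bound, we apply Proposition~\ref{p: bounded} to $X^{[2M]}$ with
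$$L^{p/2}=B,\qquad r=n,\qquad v^2=2B\bigl(N\|V\|+M^2+nN\bigr).$$
Note that $B\geq1$ by isotropy. The first two conditions in \eqref{eq: abc} hold because $\tr\,V\leq n\|V\|$.
For the third, we use $N^{4/p}\leq n^{1-\eps}N$ and $p/4\geq1/\kappa$:
$$NB(2M)^{2-p/2}\leq2B\,n^{-\eps p/4}(M^2)^{1-p/4}(nN)^{p/4}\leq n^{-\eps/\kappa}v^2.$$
Together with Lemma~\ref{l: trunc}, this gives $\Exp\|Z\|\leq K(\sqrt{N\|V\|}+M+\sqrt{nN})$.
The last summand can be dropped. Indeed, by Lemma~\ref{l: trunc} again,
$$\sqrt{N\|V\|}\geq\sqrt{N/n}\,\bigl(\Exp\|X^{[2M]}\|^4\bigr)^{1/2}\geq\sqrt{N/n}\,(n-2M/N)\geq\sqrt{nN}-2M.$$
If $p=4$, then $\|V\|\leq Bn$ by \eqref{eq: holder}, while $C\,\Exp\|Z\|\geq\sqrt{nN}$ by Lemma~\ref{l: lower}.
\end{proof}

\section{Proof of Theorem~\ref{t: edges}}\label{s: edges}

Let $\rho_y$ be the Marchenko--Pastur law. Its support has least point $(1-\sqrt y)_+^2$ and greatest point $(1+\sqrt y)^2$.
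For $t>0$, the number $g:=\int(x+t)^{-1}d\rho_y(x)$ satisfies $g\,\bigl(t+\frac1{1+yg}\bigr)=1$; see \cite{BS}.
The next lemma, proved by the usual resolvent method, shows that the spectrum reaches both edges.

\begin{lemma}\label{l: MP}
Let $X=X^{(n)}$ be isotropic and satisfy \eqref{eq: B} with fixed $p>2$ and $B$. Suppose that $n/N\to y\in(0,\infty)$ and
$\Exp\bigl|\|X\|^2/n-1\bigr|\to0$. Then for any deterministic unit vectors $u=u_n$, the spectral measure of $\Sigma_N$ at $u$
converges weakly to $\rho_y$ in probability.
\end{lemma}
\begin{proof}
We may assume $p\leq4$. Fix $t>\sqrt y$. Let $G:=(\Sigma_N+t)^{-1}$ and $H:=\Exp G$, and let $G_i$ be defined as $G$ with the $i$-th summand of $\Sigma_N$ removed.
By the Sherman--Morrison formula,
$$0\leq u^T(G_i-G)u\leq\langle X_i,G_iu\rangle^2/N,$$
and the right-hand side has $L_{p/2}$ norm $O(1/N)$. The martingale differences of $u^TGu$ with respect to $X_1,\dots,X_N$ thus have
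$L_{p/2}$ norms $O(1/N)$. As $1<p/2\leq2$, Burkholder's inequality gives $\Exp|u^T(G-H)u|^{p/2}=O(N^{1-p/2})$. Hence, uniformly in $u\in\Sph^{n-1}$,
\begin{equation}\label{eq: iso}
\Exp|u^T(G-H)u|+\Exp|u^T(G_1-H)u|\to0.
\end{equation}

Put $\Delta:=\|H-g\,\Id_n\|$, $\omega:=(1+X_1^TG_1X_1/N)^{-1}$ and $\omega_0:=(1+yg)^{-1}$.
Since $X_1$ is independent of $G_1$, \eqref{eq: iso} and the assumption on $\|X\|$ give
$|X_1^TG_1X_1/N-yg|\leq y\Delta+\zeta$, where $\zeta\geq0$ and $\Exp\zeta\to0$.
Consequently, $|\omega-\omega_0|\leq y\Delta+\min(\zeta,1)$. Next,
$$\Id_n-tH=\Exp X_1X_1^TG=\Exp\,\omega X_1X_1^TG_1=\omega_0\Exp G_1+\Exp(\omega-\omega_0)X_1X_1^TG_1.$$
By \eqref{eq: iso}, $\|\Exp G_1-H\|\to0$. By isotropy and H\"older's inequality, uniformly in $a\in\Sph^{n-1}$,
$$\bigl|\Exp(\omega-\omega_0)\langle X_1,a\rangle\langle X_1,G_1a\rangle\bigr|\leq y\Delta/t+o(1).$$
Therefore $(t+\omega_0)\Delta=\|\Id_n-(t+\omega_0)H\|\leq y\Delta/t+o(1)$. As $t^2>y$, we get $\Delta\to0$.
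So $u^TGu\to g$ in probability for every $t>\sqrt y$. Convergence of Stieltjes transforms on a half-line implies the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t: edges}]
Choose $M=(1+o(1))n$ with $\Prob\{\max_i\|X_i\|^2>M\}\to0$. By \eqref{eq: holder},
$\|\Exp XX^T\ind_{\{\|X\|^2>M\}}\|\to0$. It follows that $\Exp(\|X\|^2/n-1)_+\to0$, and hence $\Exp|\|X\|^2/n-1|\to0$.
Lemma~\ref{l: MP} now shows that, up to errors tending to zero in probability,
$$\lambda_{\min}(\Sigma_N)\leq(1-\sqrt y)_+^2,\qquad\lambda_{\max}(\Sigma_N)\geq(1+\sqrt y)^2.$$

For the opposite inequalities, replace $X$ by a fine rounding of $X\ind_{\{\|X\|^2\leq M\}}$. This changes $\Sigma_N$ by $o(1)$ in probability.
The new vector satisfies $\|X\|^2\leq M$, $\|\Sigma-\Id_n\|\to0$, and \eqref{eq: B} with $2B$ in place of $B$.
Take $w_s\equiv M$ and $m:=\lceil\log^2n\rceil$. By Lemma~\ref{l: tau}, $\tau^2\leq\delta NM$ with $\delta=n^{1-p/2+o(1)}$.

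Apply Lemma~\ref{l: sharp} with $\theta_+:=\min(\sqrt y,\frac1{b-1})$ for the upper bound (so $\theta_+=\sqrt y$ if $b=1$), and with
$\theta_-:=\min(\sqrt y,1)$ for the lower bound. The hypothesis of Proposition~\ref{p: leak} then holds with
$\lambda_\pm=(\Lambda_\pm-1+o(1))N$, where
$$\Lambda_+:=(1+\theta_+)(1+y/\theta_+),\qquad\Lambda_-:=(1-\theta_-)(1-y/\theta_-)=(1-\sqrt y)_+^2.$$
Note that $\Lambda_+=(1+\sqrt y)^2$ in case 2), and $\Lambda_+=by+\frac b{b-1}$ in case 3).
Fix $\eps>0$ and take $t=\eps N$. Since $d=O(N)$ and $N\,\Exp\|X\|^4=O(N^3)$, the proposition gives
$$N^{-2}\,\Exp\,\Phi(\vartheta_NZ)^2\leq n^{1-b(p/2-1)+o(1)}.$$
This tends to zero, because $b=\lfloor2/(p-2)\rfloor+1>2/(p-2)$. As $\vartheta_N\to1$, the spectrum of $\Sigma_N$ lies in
$[\Lambda_--2\eps,\Lambda_++2\eps]$ with probability tending to one.
The optimality claim in 3) is proved in the next section.
\end{proof}

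\section{Optimality}\label{s: opt}

Throughout this section, $2<p\leq4$, $n\geq2$, and $\eta$ is uniformly distributed on $\{-1,1\}^n$.

\medskip

{\bf Dependence on $n$, $N$ and $M$.}
For an isotropic vector satisfying \eqref{eq: B}, we have $n\leq M\leq B^{2/p}nN^{2/p}$. Given $1\leq s\leq N^{2/p}$, let $X=\xi\eta$ with $\xi\geq0$ independent of $\eta$.
Here $\xi^2=s$ with probability $\frac12s^{-p/2}$, and otherwise $\xi^2$ equals the constant in $[\frac12,1]$ for which $\Exp\xi^2=1$.
Then $X$ is isotropic, \eqref{eq: B} holds with a universal $B$, and $cns\leq M\leq ns$. Lemma~\ref{l: lower} gives
$$C\,\Exp\|\Sigma_N-\Id_n\|\geq\frac MN+\sqrt{\frac nN}\,s^{1-p/4},$$
which matches \eqref{eq: main exp}.

\medskip

{\bf The outlier in Theorem~\ref{t: edges}.}
Let $J:=\lceil n^{p/2-1}\rceil$, and let $\Gamma$ be a $Jn\times n$ standard Gaussian matrix.
Chevet's inequality \cite{LT} gives $\Exp\|\Gamma\|_{\ell_2\to\ell_p}\leq C(\sqrt n+(Jn)^{1/p})\leq C'\sqrt n$.
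Let $U$ be obtained by replacing each of the $J$ square blocks of $\Gamma$ with the orthogonal factor of its polar decomposition.
Then $\Exp(\Gamma\,|\,U)=\gamma_nU$ with $\gamma_n\geq c\sqrt n$. By Jensen's inequality, some realization of $U$ has $\|U\|_{\ell_2\to\ell_p}\leq C$.
Fix it, and let $X$ be $\pm\sqrt n$ times a uniformly chosen row of $U$, with a random sign. Then $X$ is isotropic, $\|X\|^2=n$, and
$$\Exp|\langle X,a\rangle|^p=\frac{n^{p/2}}{Jn}\,\|Ua\|_p^p\leq C^4,\qquad a\in\Sph^{n-1}.$$

Suppose that $(b-1)\sqrt y>1$, and fix $\lambda$ with $(1+\sqrt y)^2<\lambda<by+\frac b{b-1}$.
On $((1+\sqrt y)^2,\infty)$, the decreasing function $\lambda\mapsto\int(\lambda-x)^{-1}d\rho_y(x)$ is the inverse of
$z\mapsto\frac1z+\frac1{1-yz}$, $0<z<\frac1{y+\sqrt y}$. Taking $z=\frac1{by}$, we see that
\begin{equation}\label{eq: bbp}
by\int\frac{d\rho_y(x)}{\lambda-x}>1.
\end{equation}
Fix a small $\eps>0$. Since $b\leq p/(p-2)$, we have $(Jn)^{1-1/b}\leq2n$. By the birthday problem, with probability bounded away from zero,
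some row $u$ is chosen $b$ times among the first $\lfloor\eps N\rfloor$ samples.
Condition on these samples, and let $\Sigma'$ be the contribution of the remaining ones to $\Sigma_N$. Then $\Sigma_N\succeq\Sigma'+\frac{bn}Nuu^T$.
If $\lambda_{\max}(\Sigma_N)<\lambda$, then $\lambda_{\max}(\Sigma')<\lambda$ and $\frac{bn}Nu^T(\lambda-\Sigma')^{-1}u<1$.
For small enough $\eps$, the conditional probability of this tends to zero, by \eqref{eq: bbp} and Lemma~\ref{l: MP} applied to the remaining samples.
Hence $\liminf\Prob\{\lambda_{\max}(\Sigma_N)\geq\lambda\}>0$, which completes the proof of 3).

\medskip

{\bf Dependence on $p$.}
In the last example take $N=n$. Since $\lceil\kappa\rceil<p/(p-2)$, some row is chosen $\lceil\kappa\rceil$ times with probability tending to one.
Then $\|\Sigma_N-\Id_n\|\geq\kappa-1$, so the factor $\kappa$ in \eqref{eq: main exp} is needed.
For the factor $\sqrt\kappa$, let $X$ be uniform on $\{\pm\sqrt n\,e_j\}_{j\leq n}$, with $n$ large, and let $p=2+2/\log n$.
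Then $\kappa=\log n$ and one can take $L=e$, $r=n$, while the error has order $\sqrt{n\log n/N}$ for all $N\geq n\log n$.

\medskip

{\bf The range in Theorem~\ref{t: two}.}
Let $p<4$, let $n$ be large, let $N^{4/p-1}\geq n$, and put $s:=N^{2/p}$. With probability $n/N$, let $X$ be uniform on $\{\pm\sqrt s\,e_j\}_{j\leq n}$.
Otherwise let $X=c_0\eta$, where $c_0=1+o(1)$ is chosen to make $X$ isotropic.
Then \eqref{eq: B} holds with a universal $B$, $M\leq s$, and $N\|V\|\leq s^2+CnN\leq C's^2$.
If $k_j$ is the number of samples equal to $\pm\sqrt s\,e_j$, then $Z_{ii}-Z_{jj}=s(k_i-k_j)$.
The $k_j$ are the occupancy numbers of about $n$ balls in $n$ boxes. Hence
$$\Exp\|Z\|\geq c\,s\,\frac{\log n}{\log\log n},$$
and the upper bound of Theorem~\ref{t: two} fails.
In this range of $N$ the estimate \eqref{eq: main exp} remains optimal for the class, but we do not know the order of the error
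for each individual distribution.

\begin{thebibliography}{99}

\bibitem{AZ}
P. Abdalla, N. Zhivotovskiy, Covariance estimation: optimal dimension-free guarantees for adversarial corruption and heavy tails,
J. Eur. Math. Soc. {\bf 28} (2026), 1809--1847. arXiv:2205.08494

\bibitem{ALPT}
R. Adamczak, A. E. Litvak, A. Pajor, N. Tomczak-Jaegermann, Quantitative estimates of the convergence of the empirical covariance
matrix in log-concave ensembles, J. Amer. Math. Soc. {\bf 23} (2010), 535--561.

\bibitem{BS}
Z. D. Bai, J. W. Silverstein, {\it Spectral analysis of large dimensional random matrices}, 2nd ed., Springer, 2010.

\bibitem{BY}
Z. D. Bai, Y. Q. Yin, Limit of the smallest eigenvalue of a large-dimensional sample covariance matrix,
Ann. Probab. {\bf 21} (1993), 1275--1294.

\bibitem{BBP}
J. Baik, G. Ben Arous, S. P\'ech\'e, Phase transition of the largest eigenvalue for nonnull complex sample covariance matrices,
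Ann. Probab. {\bf 33} (2005), 1643--1697.

\bibitem{BKNPW}
A. S. Bandeira, D. Kunisky, P. Nizi\'c-Nikolac, L. Pesenti, R. Wang, Matrix concentration and equivalent operators on Fock spaces, arXiv:2610.01982.

\bibitem{BvH}
T. Brailovskaya, R. van Handel, Universality and sharp matrix concentration inequalities, Geom. Funct. Anal. {\bf 34} (2024), 1734--1838.

\bibitem{CT}
D. Chafa\"\i, K. Tikhomirov, On the convergence of the extremal eigenvalues of empirical covariance matrices with dependence,
Probab. Theory Related Fields {\bf 170} (2018), 847--889.

\bibitem{Chihara}
T. S. Chihara, {\it An introduction to orthogonal polynomials}, Gordon and Breach, 1978.

\bibitem{GLPT}
O. Gu\'edon, A. E. Litvak, A. Pajor, N. Tomczak-Jaegermann, On the interval of fluctuation of the singular values of random matrices,
J. Eur. Math. Soc. {\bf 19} (2017), 1469--1505.

\bibitem{H}
D. Heidary, SparseStack is an optimal oblivious subspace embedding, arXiv:2609.02978.

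\bibitem{JMSW}
M. Jirak, S. Minsker, Y. Shen, M. Wahl, Concentration and moment inequalities for sums of independent heavy-tailed random matrices, arXiv:2407.12948.

\bibitem{LT}
M. Ledoux, M. Talagrand, {\it Probability in Banach spaces}, Springer, 1991.

\bibitem{Lehner}
F. Lehner, Computing norms of free operators with matrix coefficients, Amer. J. Math. {\bf 121} (1999), 453--486.

\bibitem{LLLXZ}
Y. Li, Z. Lin, Y. Liu, J. Xie, H. Zhao, Staircase phase transitions for the extreme eigenvalues of heavy-tailed sample correlation matrices, arXiv:2610.06731.

\bibitem{MP}
S. Mendelson, G. Paouris, On the singular values of random matrices, J. Eur. Math. Soc. {\bf 16} (2014), 823--834.

\bibitem{R}
M. Rudelson, Random vectors in the isotropic position, J. Funct. Anal. {\bf 164} (1999), 60--72.

\bibitem{SV}
N. Srivastava, R. Vershynin, Covariance estimation for distributions with $2+\varepsilon$ moments, Ann. Probab. {\bf 41} (2013), 3081--3111.

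\bibitem{T}
K. Tikhomirov, Sample covariance matrices of heavy-tailed distributions, Int. Math. Res. Not. IMRN {\bf 2018}, no.~20, 6254--6289.

\bibitem{Tropp}
J. A. Tropp, The expected norm of a sum of independent random matrices: an elementary approach, in {\it High Dimensional Probability VII}, Springer, 2016.

\bibitem{V}
R. Vershynin, How close is the sample covariance matrix to the actual covariance matrix?, J. Theoret. Probab. {\bf 25} (2012), 655--686.

\bibitem{YBK}
Y. Q. Yin, Z. D. Bai, P. R. Krishnaiah, On the limit of the largest eigenvalue of the large-dimensional sample covariance matrix,
Probab. Theory Related Fields {\bf 78} (1988), 509--521.

\end{thebibliography}
\end{document}
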